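# Sorting with Random Comparator Faults: Bounds and Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sorting circuit puts $n$ keys in order using a fixed sequence of compare–exchange operations. In the passive fault model of Yao and Yao (1985), each comparator independently does nothing with probability $\rho$. We determine, up to absolute constants, the smallest depth and size of a circuit that still sorts every input with probability at least $1-\delta$. The optimal depth is $\Theta\big(\log n+\frac{\log(n/\delta)}{\log(1/\rho)}\big)$, and the optimal size is $n$ times larger. In particular, depth $O(\log n)$ and size $O(n\log n)$ suffice for any fixed $\rho<1$ and polynomially small $\delta$. This removes a factor $\log\log n$ from the construction of Leighton, Ma, and Plaxton, and disproves the conjecture of Yao and Yao that $\omega(n\log n)$ comparators are needed. The circuit is explicit and follows a two-stage plan from noisy adaptive group testing: partial recovery, followed by correction of the few remaining errors.

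**Index Terms:** Sorting circuits, fault tolerance, partial recovery, expander graphs

## I. Introduction

A sorting circuit acts on $n$ wires, each carrying one key. For $i<j$, the comparator $[i:j]$ performs the operation

$$(x_i,x_j)\mapsto(\min\{x_i,x_j\},\max\{x_i,x_j\}).$$

The comparators are fixed in advance, which makes such circuits a basic model for sorting in hardware and in parallel [2]. Ajtai, Komlós, and Szemerédi (AKS) showed that depth $O(\log n)$ and size $O(n\log n)$ suffice, and both are optimal [3].

Yao and Yao [4] asked what it costs to tolerate *passive faults*, under which a comparator leaves both keys where they are. For a constant fault probability, the following is known:

- Repeating each AKS comparator $O(\log n)$ times gives depth $O(\log^2n)$.
- Yao and Yao conjectured that some overhead is unavoidable, namely, that sorting and even merging require $\omega(n\log n)$ comparators (see [4] and the discussion in [5]).
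- Leighton, Ma, and Plaxton attained depth $O(\log n\log\log n)$ and size $O(n\log n\log\log n)$ [5].
- Depth $O(\log n)$ is attainable when only one key is out of place [6], [7].

We show that a constant factor of overhead suffices for sorting arbitrary inputs, and we find the optimal dependence on all parameters.

### A. Problem Setup

A *circuit* is a sequence of layers, each consisting of comparators on disjoint pairs of wires. Every comparator sends the minimum to the lower-numbered wire, which we picture on the left. Keys cannot be copied, and there are no spare wires. The *depth* is the number of layers, and the *size* is the number of comparators.

Each comparator belongs to the fault set $F$ independently with probability $\rho\in(0,1)$, and the comparators in $F$ are deleted. The error probability is

$$P_{\rm e}:=\mathbb P[\text{the remaining circuit fails to sort some input}].$$

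Thus, a single realization of the faults must work for all inputs. We let $D^*(n,\rho,\delta)$ and $S^*(n,\rho,\delta)$ be the smallest depth and size for which $P_{\rm e}\le\delta$. Logarithms are natural, and we write

$$\Lambda:=\frac{\log(n/\delta)}{\log(1/\rho)}.$$

Equal keys are never exchanged, so each key follows a definite path. We use three elementary properties, which hold with or without faults:

- **(P1)** On binary inputs, ones move only right and zeros move only left.
- **(P2)** A circuit is coordinatewise monotone and commutes with nondecreasing maps of the keys. Hence, it sorts all inputs if it sorts all binary inputs.
- **(P3)** A comparator does not increase the Hamming distance between two binary vectors. Hence, deleting one comparator changes a binary output in at most two positions.

In a binary vector with $\tau$ zeros, a wire $i$ is *misplaced* if $i\le\tau$ and it carries a one, or if $i>\tau$ and it carries a zero. The two kinds are equally numerous.

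Within a given subcircuit, the *cone* of an output wire consists of the input wires and comparators having a directed path to it, before any deletions. The output is *hit* if its cone contains a faulty comparator. At depth $d$, a cone has at most $2^d$ inputs and at most $2^d$ comparators, and each input or comparator lies in at most $2^d$ cones.

### B. Related Work

**Passive faults.** The closest work is [5], which uses a potential function to show that a modified AKS circuit makes progress despite faults, and then applies this result recursively. To our knowledge, its depth and size bounds are the best known in our model. For $k$ worst-case faults, Piotrów [6] obtained the optimal depth $\Theta(\log n+k)$ by appending a correction circuit to a sorting circuit. That approach does not directly handle a constant fault rate, under which $\Theta(n\log n)$ comparators fail.

**Stronger computational models.** When keys may be copied, Assaf and Upfal [8] tolerate more severe faults using $O(n\log^2n)$ comparators. Ma [9] gave a fault-tolerant sorting *network* of size $O(n\log n)$. In the terminology of [5], that word permits copying. We read [9] in this sense, though we have not re-examined its construction. When comparisons are chosen adaptively, $O(n\log n)$ noisy comparisons suffice [10].

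**Techniques.** Our plan comes from Scarlett's work on noisy group testing [1]. There, a first stage is asked only for partial recovery, and later stages resolve the two kinds of residual error. We also borrow the following:

- the tree of bags with geometrically varying sizes, from [3] and its simplifications [11], [12];
- the use of a potential function in the presence of faults, from [5];
- the use of (P3) ahead of a correction circuit, from the work on worst-case faults [4], [6];
- delay sequences, from packet routing [13].

The only external result needed in our proofs is the existence of explicit expanders, together with their vertex expansion (Appendix B).

### C. Contributions

Our main result is as follows.

**Theorem 1.** *For all $n\ge2$, $\rho\in(0,1)$, and $\delta\in(0,\frac12]$,*

$$D^*(n,\rho,\delta)=\Theta(\log n+\Lambda),\qquad S^*(n,\rho,\delta)=\Theta\big(n(\log n+\Lambda)\big),$$

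*with absolute implied constants. Both upper bounds are attained by one explicit circuit.*

Since a sorting circuit also merges, this disproves both forms of the Yao–Yao conjecture.

The main difficulty is that a fault-tolerant sorter must work at every distance scale, and protecting each scale separately is too expensive. Following [1], we allow the first stage to make errors. We show that for each $\tau$, repairing only $O(1+\Lambda)$ of its faults would make it sort every binary input with $\tau$ zeros. By (P3), its actual output then has only $O(1+\Lambda)$ misplaced wires. A second stage corrects these, however far they have to travel.

Section II gives the partial sorting stage, and Section III completes the achievability proof. The converse is in Section IV. Section V treats correlated and adversarial faults.

## II. Achievability (Partial Sorting)

We assume that $n=2^{H+2}-2$ for an integer $H\ge1$, and that $\rho\le\rho_0$ for an absolute constant $\rho_0$ chosen below. Both assumptions are removed in Section III. The circuit is outlined in Algorithm 1, whose terms are defined next.

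> **Algorithm 1:** Two-stage fault-tolerant sorting circuit (informal).
>
> **1.** For $t=0,\dots,H$, view the wires as lying on the edges of a tree of depth $t$. For 32 rounds, approximately sort the wires around each node, alternating between nodes of odd and even depth.
>
> **2a.** On the final tree, run $O(\log n+\Lambda)$ rounds using exact sorters on at most six wires. This brings the misplaced zeros close to their destination.
>
> **2b.** Repeat Step 2a. This moves the remaining ones into place.

### A. Tree layout

Take a complete binary tree whose root has depth $0$ and whose leaves have depth $H$. Attach an extra node $\top$, of depth $-1$, above the root. Give the root the interval of wires $\{1,\dots,n\}$. If a non-leaf $v$ has interval $I_v$, remove its first and last wires and give the two halves of the remainder to its children. At depth $j$, we then have $|I_v|=2^{H-j+2}-2$.

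In *phase* $t\in\{0,\dots,H\}$, we use the tree $T_t$ obtained by truncating at depth $t$. Define

$$g_t(j):=\lfloor2^{H+j-2t}\rfloor .$$

The *core* of a node $v$ at depth $j\in\{0,\dots,t-1\}$ is $I_v$ without its first and last $1+g_t(j)$ wires. Nodes at depth $t$ have empty cores.

To locate a wire, start at the root. As long as the wire lies in the core of the current node, move to the child whose interval contains it. The wires that stop at $v$ form two *blocks*, one on each side of the midpoint of $I_v$. We say that both blocks lie on the edge from $v$ to its parent.

The *bag* of a node is the set of wires on its incident edges. For $v$ at depth $j$, set

$$a_t(v):=\max\{1,2^{H+j-2t}\},$$

using $j=0$ when $v=\top$. The values at adjacent nodes differ by a factor of at most two. The following lemma is proved in Appendix A.

**Lemma 1.** *The layout has the following properties.*

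1. *From left to right, the blocks correspond to the successive edge traversals in the depth-first tour of $T_t$ from $\top$ to $\top$.*
2. *The bag of $v$ has at most $20a_t(v)$ wires, and each of its blocks has at least $a_t(v)/2$ wires.*
3. *For any wire, the endpoints of its edges in phases $t$ and $t+1$ are all within tree distance $3$ of one another.*
4. *In phase $H$, every block is a single wire.*

In *round* $r$, the nodes whose depth has the parity of $r$ are *active*. Every edge has exactly one active endpoint, so the active bags partition the wires.

### B. Approximate sorting within a bag

Fix $\eta:=2^{-46}$. The next lemma, proved in Appendix B, says that a key can be left far behind only by a nearby fault or by many other keys of the same value.

**Lemma 2.** *There is a constant $d_0$ such that for every $z$ there is a circuit $G_z$ on $z$ wires, of depth at most $d_0$, with the following property.*

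*Fix a binary input, a fault set, and $\sigma\in\{0,\dots,z\}$. Let $q$ be the number of ones on the inputs $1,\dots,\sigma$. Call an output $i\le\sigma$ **stuck** if it carries a one, is not hit, and satisfies*

$$\sigma-i+1\ge q+\eta z .$$

*Then each stuck output can be assigned $1/\eta$ inputs from its cone, all among $1,\dots,\sigma$ and all carrying ones, with no input assigned twice. In particular, at most $\eta q$ outputs are stuck.*

*The mirror-image statement holds for zeros on the wires $\sigma+1,\dots,z$.*

Stage 1 has 32 rounds per phase, for a total of $R_1:=32(H+1)$ rounds. In each round, we apply $G_z$ to every active bag, where $z$ is the size of the bag and its wires are taken in increasing order. The depth is $O(\log n)$.

**Theorem 2.** *Let*

$$q_0:=\Big\lceil\frac{2\big(R_1+\log(2n/\delta)\big)}{\log(1/\rho)}\Big\rceil=O(1+\Lambda).$$

*With probability at least $1-\delta/2$, the following holds for every $\tau\in\{1,\dots,n-1\}$. There is a set $X_\tau\subseteq F$ with $|X_\tau|\le q_0$ such that, under any fault set contained in $F\setminus X_\tau$, Stage 1 sorts every binary input with $\tau$ zeros.*

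*Consequently, under $F$ itself, every binary input leaves Stage 1 with at most $q_0$ misplaced ones and at most $q_0$ misplaced zeros.*

### C. Proof of Theorem 2

The last sentence follows from the rest by (P3). Fix $\tau$. In Steps 1–3, we give a deterministic condition under which Stage 1 sorts. In Step 4, we show that a few repairs enforce it. Cones are always taken within a single round.

**Step 1 (Weights).** A *chain* of length $h\ge0$ from wire $i$ at round $r$ is a sequence $i=i_0,i_1,\dots,i_h$, with $r+h-1\le R_1$, such that $i_{j-1}$ is in the cone of $i_j$ in round $r+j-1$. Its number of *hits* is the number of $j\ge1$ for which $i_j$ is hit in that round. Define

$$\psi_r(i):=\max 2^{\,8\cdot\text{hits}-h}\ \ge1,$$

where the maximum is over all such chains. If $i'$ is in the cone of $i$ in round $r$, then extending chains by one step gives

$$\psi_{r+1}(i)\le2\psi_r(i'),\qquad\text{and}\qquad\psi_{r+1}(i)\le2^{-7}\psi_r(i')\ \text{ if $i$ is hit}.\tag{1}$$

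Each phase has a *target node* $v^*$, chosen as follows. If wires $\tau$ and $\tau+1$ lie in different blocks, $v^*$ is the node that the tour visits between those blocks. Otherwise, take the end of their common block that is nearer to the gap between them, and let $v^*$ be the node visited there. In both cases, $v^*$ is an endpoint of the edge of wire $\tau$.

For a round $r$ in this phase, let $Z_r$ be the bag of $v^*$. We call a fault set *benign* if

$$E_r:=\sum_{i\in Z_r:\ \psi_r(i)>1}\psi_r(i)\le\eta|Z_r|\qquad\text{for every }r.\tag{2}$$

We need one geometric fact. Let $v\ne v^*$, let $e$ be the edge from $v$ toward $v^*$, and let $i\le\tau$ be a wire in the bag of $v$ that is not on $e$. Then

$$\text{at least }a_t(v)/4\text{ wires of this bag lie in }[i,\tau].\tag{3}$$

Indeed, the edge of $i$ is not incident to $v^*$, so the block of $i$ precedes the chosen visit to $v^*$. The tour must traverse $e$ between that block and the visit. By the choice of the visit, at least half of the block for this traversal lies at or before $\tau$. Lemma 1(2) then gives (3). The mirror statement holds for $i>\tau$.

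**Step 2 (A single round).** Assume that the fault set is benign, and fix a binary input with $\tau$ zeros. Consider round $r$ of phase $t$, and write $s:=a_t(v^*)$. Define

$$\Phi_r:=\sum_{i\text{ misplaced before round }r}16^{d(i)}\psi_r(i),$$

where $d(i)$ is the tree distance from $v^*$ to the active endpoint of the edge of $i$. Let $\Phi_r'$ be the corresponding sum after the round, using $\psi_{r+1}$ and the inactive endpoints. Within a phase, $\Phi_{r+1}=\Phi_r'$. We claim that

$$\Phi_r\le\frac s8\quad\Longrightarrow\quad\Phi_r'\le\frac{\Phi_r}2+2^{-34}s.\tag{4}$$

For an output $i$, let $i'$ be the input from which its key came. The map $i\mapsto i'$ is injective, and $i'$ lies in the cone of $i$. By (P1), $i'$ is misplaced whenever $i$ is.

*Bags other than that of $v^*$.* Let $v$ be active and at distance $d\ge1$ from $v^*$. Its bag has size $z\le20a_t(v)$, and its number $q$ of misplaced inputs satisfies

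$$q\le16^{-d}\,\Phi_r\le\frac{16^{-d}s}{8}\le\frac{a_t(v)}8.$$

Hence $q+\eta z\le a_t(v)/4$. There are three cases for a misplaced output $i$.

- If $i$ is on the edge toward $v^*$, its new distance is $d-1$. By (1), its contribution is at most $\frac18\cdot16^d\psi_r(i')$.
- If $i$ is hit, its new distance is at most $d+1$. The second bound in (1) again gives at most $\frac18\cdot16^d\psi_r(i')$.
- Otherwise, (3) shows that $i$ is stuck in the sense of Lemma 2, where $\sigma$ is the number of bag wires at most $\tau$. By (1), its contribution is at most $32\eta$ times the total contribution to $\Phi_r$ of its $1/\eta$ assigned inputs. These inputs are misplaced.

No input is assigned twice. Thus, all of these bags together contribute at most $(\frac18+32\eta)\Phi_r$.

*The bag of $v^*$, when active.* Suppose that it has $z$ wires, that $\sigma$ of them are at most $\tau$, and that $y$ of them carry zeros. There are exactly $\tau$ zeros overall, so $|y-\sigma|$ is at most the number of misplaced wires outside the bag. All other active nodes are at distance at least two from $v^*$, and hence

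$$|y-\sigma|\le\Phi_r/256.$$

Number the bag wires $1,\dots,z$, and apply Lemma 2 with the whole bag as the prefix. At most $\eta z$ outputs in positions up to $y+1-\eta z$ carry a one and are not hit. Therefore, at most $\max\{\sigma-y,0\}+2\eta z$ misplaced ones are not hit. Adding the mirror bound for zeros, at most $|y-\sigma|+4\eta z$ misplaced outputs are not hit.

Each misplaced output contributes $16\psi_{r+1}(i)\le32\psi_r(i')$. Those with $\psi_r(i')>1$ contribute at most $32E_r$ in total. The others contribute at most $32$ each, and by (1) they are not hit. Using (2) and $z\le20s$, the bag contributes at most

$$32\big(|y-\sigma|+5\eta z\big)\le\frac{\Phi_r}8+3200\,\eta s\le\frac{\Phi_r}8+2^{-34}s.$$

Adding the two contributions proves (4).

**Step 3 (All rounds).** We show by induction that every phase ends with $\Phi'\le2^{-32}s$.

In phase $0$, each bag contains all the wires. In the first round in which $v^*$ is active, there are no other bags and $y=\sigma$. The calculation above then gives $\Phi'\le2^{-34}s$ regardless of the input. By (4), the potential stays at most $2^{-33}s$ for the rest of the phase.

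When the phase changes, Lemma 1(3) shows that both $v^*$ and the relevant endpoint of each wire move by at most $3$. The potential therefore grows by a factor of at most $16^6=2^{24}$. Moreover, $a_{t+1}(v)\ge a_t(v)/4$ for each $v$, so the new value $s_{\rm new}$ is at least $s/32$. The next phase thus starts with

$$\Phi\le2^{-8}s\le s_{\rm new}/8.$$

Applying (4) for 32 rounds gives $\Phi'\le(2^{-35}+2^{-33})s_{\rm new}\le2^{-32}s_{\rm new}$, which completes the induction.

In phase $H$, we have $s=1$, so the final potential is less than one. Every misplaced wire would contribute at least one, so the output is sorted.

**Step 4 (Choosing the repairs).** Set

$$\Delta:=2^{d_0},\qquad\kappa:=\frac{\eta}{2^9\Delta^2},\qquad\rho_0:=\Big(\frac{\kappa}{4e\Delta^2}\Big)^{16}.$$

For $h\ge1$, an *$(r,h)$-pattern* is a set of $\lceil h/8\rceil$ comparators obtained as follows. Take a chain of length $h$ from a wire of $Z_r$ at round $r$, and select $\lceil h/8\rceil$ of its steps. For each selected step $j$, take one comparator from the cone of $i_j$. The number of such patterns is at most

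$$M_{r,h}:=|Z_r|(2\Delta^2)^h.$$

An *$(r,h)$-cluster* is a union of $u_{r,h}:=\lceil\kappa^h|Z_r|\rceil$ pairwise disjoint $(r,h)$-patterns.

*A fault set containing no cluster is benign.* Fix $(r,h)$, and take a maximal family of disjoint patterns contained in the fault set. It has fewer than $\kappa^h|Z_r|$ members, and so covers at most $h\kappa^h|Z_r|$ comparators.

Any chain of length $h$ from $Z_r$ with more than $h/8$ hits yields a faulty pattern, which must meet this family. A given comparator lies in at most $\Delta$ cones, so it can arise in this way from at most $\Delta^{h+1}\le\Delta^{2h}$ starting wires.

If $\psi_r(i)>1$, the maximizing chain has some length $h\ge1$ and more than $h/8$ hits, and $\psi_r(i)\le2^{7h}$. It follows that

$$E_r\le\sum_{h\ge1}2^{7h}\Delta^{2h}h\kappa^h|Z_r|\le|Z_r|\sum_{h\ge1}(\eta/2)^h\le\eta|Z_r|.$$

*Few repairs remove all clusters.* Starting from $F$, repeatedly remove a cluster until none remains. Let $X_\tau$ be the union of the removed clusters. Every subset of $F\setminus X_\tau$ contains no cluster, and is therefore benign.

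The removed clusters are pairwise disjoint and entirely faulty. Summing over all families $\mathcal C$ of pairwise disjoint clusters gives

$$\mathbb E\big[\rho^{-|X_\tau|/2}\big]\le\sum_{\mathcal C}\prod_{C\in\mathcal C}\rho^{|C|/2}\le\exp\Big(\sum_C\rho^{|C|/2}\Big).\tag{5}$$

Write $u=u_{r,h}$. There are at most $(eM_{r,h}/u)^u$ clusters of type $(r,h)$, each of size at least $uh/8$. Since $\rho\le\rho_0$, their contribution to the last sum is at most

$$\Big(e\,(2\Delta^2/\kappa)^h\rho^{h/16}\Big)^u\le2^{-h}.$$

The right-hand side of (5) is therefore at most $e^{R_1}$. Markov's inequality gives

$$\mathbb P[|X_\tau|>q_0]\le e^{R_1}\rho^{q_0/2}\le\frac{\delta}{2n},$$

and a union bound over $\tau$ completes the proof. $\square$

## III. Achievability (Exact Sorting)

Stage 2 uses the tree $T_H$, in which each block is one wire and each bag has at most six wires. In each round, every active bag is sorted by a circuit of at most 15 comparators. We call this operation *faulty* if any of those comparators is faulty.

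A *walk* through $R$ rounds is a sequence $v_1,\dots,v_R$ of successively adjacent nodes, with $v_r$ active in the $r$-th of these rounds. It encounters the operation performed at $v_r$ in that round.

### A. Correcting one kind of error

**Lemma 3.** *Consider a binary input in which all wires after $\sigma$ carry ones, and at most $q$ of the first $\sigma$ wires carry ones. Suppose that every walk through $R$ rounds encounters at most $f$ faulty operations. If*

$$R>2H+2f+3q,$$

*then these rounds sort the input. The mirror-image statement holds for zeros.*

*Proof.* Replace the ones in the first $\sigma$ positions by distinct values in $(0,1)$. We call these *tokens*, and number them $1,2,\dots$ in decreasing order of value. By (P2), it suffices to sort this new input. The ones after position $\sigma$ never move.

Let $\sigma_\ell:=\sigma-\ell+1$. Call token $\ell$ *late* if its position is less than $\sigma_\ell$. If no token is late, the sequence is sorted. Suppose instead that some token $\ell_{R+1}$ is late after round $R$. We trace a delay sequence backward in time.

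Given a token $\ell_{r+1}$ that is late after round $r$, let $v_r$ and $v_{r+1}$ be the endpoints of its edge, with $v_r$ active in round $r$. Let $\ell_r$ be the smallest index of a token in the bag of $v_r$ that was late before that round.

Such a token exists, and $\ell_r\le\ell_{r+1}$. Otherwise, all keys in the bag that are at least as large as token $\ell_{r+1}$ would start in positions at least $\sigma_{\ell_{r+1}}$. By (P1) and (P2), they would remain there, a contradiction.

This defines a walk. Let $D_r$ be the distance from $v_r$ to the nearer endpoint of the edge of wire $\sigma_{\ell_r}$. Consecutive wires lie on edges that share a node, so in every round,

$$D_r\ge D_{r+1}-1-(\ell_{r+1}-\ell_r).\tag{6}$$

Now suppose that $\ell_r=\ell_{r+1}=\ell$ and that the operation is not faulty. Every larger key in the bag starts to the right of $\sigma_\ell$. After sorting, token $\ell$ is therefore at or beyond the last bag wire that is at most $\sigma_\ell$. Since it is still late, it is on that wire, and $\sigma_\ell$ is not in the bag.

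The tour thus leaves $v_r$ along the token's wire and reaches wire $\sigma_\ell$ before returning to $v_r$. This gives

$$D_r=D_{r+1}+1.\tag{7}$$

Equation (7) holds in all but at most $f+q$ rounds, and the total change in $\ell_r$ is at most $q$. Summing (6) and (7), we obtain

$$2H\ge D_1\ge R-2(f+q)-q,$$

contrary to the assumption. The statement for zeros follows by reflecting the layout. $\square$

### B. Proof of the upper bounds in Theorem 1

Steps 2a and 2b each consist of

$$R_2:=3H+4q_0+\Big\lceil\frac{16\log(4n/\delta)}{\log(1/\rho)}\Big\rceil$$

rounds. In either step, there are at most $n3^{R_2}$ walks. The probability that one of them encounters more than $R_2/8$ faulty operations is at most

$$n\,3^{R_2}2^{R_2}(15\rho)^{R_2/8}\le n\rho^{R_2/16}\le\frac\delta4,\tag{8}$$

where we used $\rho\le\rho_0<10^{-16}$.

With probability at least $1-\delta$, the conclusion of Theorem 2 holds and neither step contains such a walk. In that case, Lemma 3 applies to both steps with $f=R_2/8$ and $q=q_0$. Fix any non-constant binary input, and let $\tau$ be its number of zeros.

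**Step 1.** The output $x$ of Stage 1 has $q'\le q_0$ zeros after position $\tau$.

**Step 2a.** Let $x'\le x$ be obtained by setting the first $\tau$ entries to zero. By the mirror form of Lemma 3, this step sorts $x'$, which has $\tau+q'$ zeros. By monotonicity, the actual output has ones in all positions after $\tau+q'$.

**Step 2b.** The first $\tau+q'$ positions now contain exactly $q'$ ones. Lemma 3 shows that this step sorts the sequence.

By (P2), the faulty circuit sorts all inputs. Its depth is at most $d_0R_1+30R_2=O(\log n+\Lambda)$, and its size is at most $n/2$ times its depth.

For general $n$, use the construction for the smallest admissible $n'\ge n$, which satisfies $n'\le3n$. Regard the extra wires on the right as carrying $+\infty$. Comparators touching them never act, so these wires and comparators can be removed.

For $\rho>\rho_0$, take the circuit designed for $\rho_0$ and repeat each layer $\lceil\log\rho_0/\log\rho\rceil$ times. A repeated comparator fails only if all its copies fail, which has probability at most $\rho_0$. The preceding proofs use only upper bounds on fault probabilities, so they still apply. The depth is $O(\Lambda)$. $\square$

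## IV. Converse

The converse of [1] compares two instances that differ in one item, and counts the tests that can tell them apart. The circuit analog uses inputs that differ from the sorted order by one adjacent transposition. The role of such inputs is classical [2], [4], and we include the short argument to obtain the dependence on all parameters.

**Theorem 3.** *If $P_{\rm e}\le\delta\le\frac12$, then the size is at least*

$$\max\Big\{\log_2n!,\ \frac{(n-1)\Lambda}{4}\Big\},$$

*and the depth is at least $2/n$ times this quantity.*

*Proof.* Some subset of the comparators sorts all $n!$ permutations. Different permutations must produce different sets of exchanges, which gives the first term.

Let $m_i$ be the number of copies of $[i:i+1]$. If keys $i$ and $i+1$ of a sorted sequence of distinct keys are exchanged, no other comparator can change the sequence. At least one of these copies must therefore work for every $i$. By independence and convexity,

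$$1-\delta\le\prod_{i=1}^{n-1}(1-\rho^{m_i})\le\exp\big(-(n-1)\rho^{\bar m}\big),$$

where $\bar m$ is the average of the $m_i$. Using $-\log(1-\delta)\le2\delta\log2$ and $n/\delta\ge4$, we obtain

$$\bar m\log\frac1\rho\ge\log\frac n\delta-\log(4\log2)\ge\frac14\log\frac n\delta.$$

This gives the second term. The depth bound follows because a layer has at most $n/2$ comparators. $\square$

Together with Section III, this proves Theorem 1.

## V. Other Fault Models

The achievability proof also tolerates dependence between faults, as well as an adversary who sees them. Call a random set $F$ *$\rho$-bounded* if $\mathbb P[A\subseteq F]\le\rho^{|A|}$ for every set $A$ of comparators.

**Theorem 4.** *Let $n\ge2$, $\rho\in(0,\frac12]$, $\delta\in(0,\frac12]$, and $k\ge0$. There is a circuit of depth $O(\log n+k+\Lambda)$ with the following property. For any $\rho$-bounded $F$, with probability at least $1-\delta$, the circuit sorts all inputs under every fault set $F'$ with $|F'\setminus F|\le k$. This depth is optimal up to a constant factor.*

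*Proof.* First take $\rho\le\rho_0$. The distribution of $F$ was used only in (5) and (8), and both hold for $\rho$-bounded sets.

The set $F'\cap(F\setminus X_\tau)$ is covered by Theorem 2, and it differs from $F'$ in at most $q_0+k$ comparators. Stage 1 therefore leaves at most $q_0+k$ misplaced wires of each kind. Each walk in Stage 2 encounters at most $R_2/8+k$ faulty operations. Increasing $R_2$ by $7k$ restores the hypothesis of Lemma 3.

For $\rho_0<\rho\le\frac12$, repeat each layer a constant number of times as before. The repeated comparators whose copies all lie in $F$ form a $\rho_0$-bounded set, and $F'$ disables at most $k$ others.

For optimality, Theorem 3 applies to independent faults. In addition, each $[i:i+1]$ must appear at least $k+1$ times. $\square$

This extends the $\Theta(\log n+k)$ bound of [6] to circuits in which a constant fraction of the comparators also fail at random.

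## VI. Conclusion

We have determined the optimal depth and size of sorting circuits under random passive faults. The main consequences are as follows:

- Any fixed fault probability below one costs only a constant factor in depth and size, contrary to the conjecture of Yao and Yao.
- Reducing the failure probability to $\delta$ adds only $O\big(\frac{\log(1/\delta)}{\log(1/\rho)}\big)$ to the depth.
- Random and worst-case faults can be tolerated together, and their costs add.

The constants in Stage 1 are very large, as is usual for constructions of AKS type, and we have not tried to reduce them. Our proofs rely on (P1), and do not cover faulty comparators that put their keys in the wrong order.

## Appendix

### A. Proof of Lemma 1

Fix $t$, and write $g=g_t$ with the convention $g(-1)=0$. For $0\le j\le t$, we have $g(j)\le2^{H-j}$, and $g$ is nondecreasing.

By induction on $j$, the wires that reach a node $v$ at depth $j$ form the interval $I_v$ with $g(j-1)$ wires removed from one end. If $j<t$, this interval contains the core of $v$. The core in turn straddles the midpoint of $I_v$ and is divided between the two children. The wires reaching $v$ therefore appear in the following order: its left block, its left subtree, its right subtree, and its right block. This proves part 1.

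The two block sizes are

$$\begin{cases}1+g(j)\ \text{ and }\ 1+g(j)-g(j-1),&j<t,\\ 2^{H-t+1}-1\ \text{ and }\ 2^{H-t+1}-1-g(t-1),&j=t.\end{cases}$$

In both cases, they lie in $[a_t(v)/2,\,2a_t(v)]$. The bag of $v$ consists of these two blocks and at most four blocks belonging to its children. A child's value of $a_t$ lies between $a_t(v)$ and $2a_t(v)$, which proves part 2. The bag of $\top$ consists of the two blocks of the root, and satisfies the same bounds. Setting $t=H$ gives part 4.

For part 3, cores can only grow when $t$ increases. A wire that stops at $v$ in phase $t$ therefore stops at $v$ or a descendant of $v$ in phase $t+1$. If $v$ has depth $t$, the wire descends by at most one level. If $v$ has depth $j<t$, then $g_{t+1}(j+2)=g_t(j)$, so the new core of each grandchild of $v$ is contained in the old core of $v$. The wire then descends by at most two levels. In either case, its old and new edges lie on a common path of length at most three. $\square$

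### B. Proof of Lemma 2

We use the following standard facts. For each $\lambda>0$, there is a constant $d_1$ such that for every $m$ one can efficiently construct a regular bipartite graph, with $m$ vertices on each side and degree at most $d_1$, whose normalized second singular value is at most $\lambda$. For large $m$, take the bipartite double cover of an expander from [14]. For bounded $m$, take the complete bipartite graph.

Such a graph is a union of at most $d_1$ perfect matchings. By Tanner's bound [15], every set $S$ on one side has a neighborhood satisfying

$$|N(S)|\ge\frac{|S|}{\lambda^2+|S|/m}.$$

Set $c:=4/\eta$ and $\lambda^2:=\eta/c^2$. If $|N(S)|<(1-1/c)m$, the bound forces $|S|/m<(c-1)\lambda^2$. Hence

$$|N(S)|\ge\min\Big\{\frac c\eta|S|,\ \Big(1-\frac1c\Big)m\Big\}.\tag{9}$$

**Construction.** Divide the wires into $c$ consecutive *cells* of size $m:=\lceil z/c\rceil$. If necessary, pad on the right with imaginary wires, and omit comparators that touch them.

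The circuit $A$ consists of passes $a=1,\dots,c$. In pass $a$, for each $b>a$ in turn, apply the matchings of the expander between cell $a$ and cell $b$. Let $G_z$ consist of $A$ followed by its mirror image. Its depth is at most $d_0:=c^2d_1$.

**Analysis of $A$.** Let $S$ be a nonempty set of stuck outputs of $A$. Some cell $a$ contains a subset $S'\subseteq S$ with $|S'|\ge|S|/c$. During pass $a$, this cell only loses ones and later cells only gain ones. Cell $a$ is not used afterward.

Every comparator touching a wire of $S'$ works, because that wire is not hit. Each such wire also carries a one throughout pass $a$. It follows that, for every $b>a$, all wires of the neighborhood $N_b(S')$ in cell $b$ carry ones at the end of the pass. These ones are distinct, and each passed through a comparator in the cone of a wire of $S'$.

Let $\mathcal B$ be the set of cells after $a$ that lie entirely within $\{1,\dots,\sigma\}$. For any $i\in S'$, the definition of being stuck and the bound $m-1<z/c$ give

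$$|\mathcal B|\,m\ge\sigma-i-2(m-1)>q-1+\frac{2z}c.$$

Suppose that $|N_b(S')|\ge(1-1/c)m$ for every $b\in\mathcal B$. Then these cells contain at least $|\mathcal B|m-z/c>q-1$ ones. Together with the one on wire $i$, this puts more than $q$ ones in the first $\sigma$ positions, contradicting (P1).

By (9), some $b\in\mathcal B$ therefore satisfies

$$|N_b(S')|\ge\frac c\eta|S'|\ge\frac{|S|}\eta.$$

Tracing these ones back gives at least $|S|/\eta$ distinct inputs that carry ones and lie in the cones of $S$. By (P1), they are among the first $\sigma$ wires.

**Analysis of $G_z$.** Given a set of stuck ones at the output of $G_z$, trace them back through the mirror circuit. They come from distinct outputs of $A$ that are no further right, and whose cones are contained in the original cones. These outputs are stuck for $A$, so the preceding bound applies.

For stuck zeros, apply the mirror argument to the second half of $G_z$. By (P1), $A$ has not increased the number of zeros after position $\sigma$. The zeros found in this way can then be traced back through $A$ to distinct inputs after position $\sigma$.

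In both cases, the cones of any set $S$ of stuck outputs contain at least $|S|/\eta$ suitable inputs. Hall's theorem, applied to $1/\eta$ copies of each stuck output, gives the required assignment. $\square$
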